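# Infinite families in the algebraic K-theory of the K(n)-local sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$, every height $n\ge1$ and $2p-1-n\le i\le 2p-2$, we find infinitely many independent $p$-torsion classes in $K_i$ of the $K(n)$-local sphere, of the $E(n)$-local sphere, and of the compact $K(n)$-local spectra. So these have nonzero negative $K$-groups when $n\geq 2p$, and the Euler characteristic of Hovey and Strickland is not injective when $n\ge 2p-1$.

## 1. Introduction

Fix a prime $p$ and a height $n\geq1$. We study the algebraic $K$-theory of the categories
$$\mathrm{Sp}_{K(n)}^{\omega}\to \mathrm{Perf}(L_n\mathbb S)\to \mathrm{Perf}(L_n\mathbb S_p)\to \mathrm{Perf}(L_{K(n)}\mathbb S).\tag{1}$$

At height one, Levy [Lev22, Theorem A] described $K(L_1\mathbb S_p)\simeq K(L_{K(1)}\mathbb S)$ using topological cyclic homology and the $K$-theory of $\mathbb Z_p$ and $\mathbb F_p$. His theorem also shows that the contribution of $\mathrm{TC}$ is infinitely generated. It starts in degree $2p-2$ for odd $p$, and in degree $1$ for $p=2$.

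At higher heights, the same paper announces joint work with Burklund computing $K(L_n\mathbb S_p)[1/p]$. Levy and Sosnilo [LS25] have since extended trace methods to many nonconnective categories, and they announce integral $\mathrm{TC}$ formulas for certain chromatic examples. We know of no earlier result at heights $n\geq2$ that gives infinite $p$-torsion, or a nonzero negative $K$-group, for the categories (1).

We extend the infinite generation in Levy's theorem to all heights, with no condition on the prime. His one degree becomes a band of $n$ degrees, which eventually crosses zero.

**Theorem A.** *Let $p$ be any prime, let $n\geq1$, and let $2p-1-n\le i\le 2p-2$. Then $K_i$ of each of the four categories (1) contains $\bigoplus_0^\infty\mathbb Z/p$. More precisely, the $p$-power torsion of $K_i(\mathrm{Sp}_{K(n)}^\omega)$ has image of infinite $p$-rank in $K_i(L_{K(n)}\mathbb S)$.*

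Hovey and Strickland [HS99, Problem 16.4] asked whether their Euler characteristic $\chi:K_0(\mathrm{Sp}_{K(n)}^\omega)\to\mathbb Z$ is an isomorphism. Levy proved that it is for $n=1$, and that every compact $K(1)$-local spectrum is the localization of a finite spectrum. Both statements fail at every prime once the height is large.

**Corollary B.** *Let $n\geq 2p-1$.*

1. *The kernel of $\chi$ contains $\bigoplus_0^\infty\mathbb Z/p$, and $\mathrm{Sp}_{K(n)}^\omega$ has uncountably many dense stable subcategories.*
2. *Some compact $K(n)$-local spectrum is not a finite cell module over $L_{K(n)}\mathbb S$. In particular, it is not the localization of a finite spectrum.*
3. *If $n\geq2p$, each category in (1) has infinitely generated $K$-groups in degrees $-1,\dots,2p-1-n$.*

The means of detecting classes is set up in Section 2. Connective covers of Lubin–Tate theory give a one-parameter deformation whose special fibre is algebraic and whose generic fibre contains $\mathrm{Perf}(L_{K(n)}\mathbb S)$. Devissage shows that inverting the parameter loses only a finite amount of relative $K$-theory mod $p$. This step follows the strategy of [Lev22], and the deformation is a $K(n)$-local form of synthetic spectra [Pst23].

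We do not compute $\mathrm{TC}$ of this deformation. Instead, in Sections 3 and 4, we map into it from a smaller category $\mathcal J$ to which trace methods apply at all primes. The spectrum $\mathrm{THH}(\mathcal J)$ is a sheaf on the conjugacy classes of the Morava stabilizer group modulo central torsion. Its stalk at a regular element is simple for two reasons: the centralizer is a torus of rank $n$, and the element fixes only the closed point of Lubin–Tate space mod $p$.

Theorem 4.4 shows that $\mathrm{TC}$ classes can be prescribed independently at finitely many regular elements. We prescribe the product of $\alpha_1$ with a degree $j$ cohomology class of the torus, where $0\le j<n$. This gives a class in $K_{2p-2-j}$. For the group $\mathbb Z_p$, the fact that $\mathrm{THH}$ spreads out over a profinite set is central to [BHLS23].

We do not determine these $K$-groups completely, and two questions remain.

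**Question 1.1.** Does Theorem A hold for $L_n^f\mathbb S$ when $n\geq2$?

Our construction uses the whole stabilizer group, which has no known telescopic counterpart.

**Question 1.2.** What is the lowest degree in which $K(L_n\mathbb S)$ has infinite $p$-torsion?

By [Lev22], our bound $2p-1-n$ is sharp for $n=1$ and $p$ odd. For $n=1$ and $p=2$ there are classes one degree lower.

### Conventions

- Categories are $\infty$-categories, $\mathrm{map}$ is the mapping spectrum, and $K$ is nonconnective $K$-theory. We write $K(\mathcal A,\mathcal A')$ for the fibre of $K(\mathcal A)\to K(\mathcal A')$.
- $\mathrm{THH}(\mathcal A;f)$ is the trace of a colimit preserving endofunctor $f$ of $\mathrm{Ind}(\mathcal A)$. A group element $x$ stands for the functor $x^*$.
- For a cosimplicial ring $A^\bullet$, we put $\mathrm{Perf}(A^\bullet)=\mathrm{Tot}\,\mathrm{Perf}(A^s)$, and similarly for $\mathrm{Mod}$.
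- $E_n$ is the Lubin–Tate theory of the Honda formal group over $k=\mathbb F_{p^n}$. We write $R=\pi_0E_n=W(k)[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mathfrak m$, and $I_j=(p,v_1,\dots,v_{j-1})$.
- $D$ is the associated division algebra, with uniformizer $\Pi$ satisfying $\Pi^n=p$. Thus $\mathbb G_n=\mathcal O_D^\times\rtimes\mathrm{Gal}(k/\mathbb F_p)=D^\times/p^{\mathbb Z}$.
- $q=2p-2$, and $C(S,-)$ denotes continuous functions on a profinite set $S$.

## 2. Localization sequences and devissage

The goal of this section is Proposition 2.4, which lets us detect classes in $K(L_{K(n)}\mathbb S)$ inside a relative $K$-group. We begin with two facts about the action of $\mathbb G_n$.

**Lemma 2.1.** *Let $x\in\mathcal O_D^\times$, and let $\mathfrak p\subset R$ be a prime containing $p$ and all elements $xa-a$. Then $[\mathbb Q_p(x):\mathbb Q_p]$ divides the height of the universal formal group over the fraction field of $R/\mathfrak p$. In particular, if $x$ has degree $n$, then $R/(p,xa-a)$ is Artinian.*

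*Proof.* The automorphism $x$ lifts to the deformation over $R/\mathfrak p$. The endomorphism ring of this deformation injects into those of its special fibre and its geometric generic fibre. So $\mathbb Q_p(x)$ embeds in the division algebra of invariant $1/h$, where $h$ is the generic height, and its degree divides $h$. Finally, $h<n$ unless $\mathfrak p=\mathfrak m$. ∎

We use the following theorem of Gross [Gro79, §3]. Let $\kappa$ be algebraically closed of characteristic $p$, and take a one-dimensional formal group over $\kappa[[s]]$ with generic height $h$, special height $h+1$, and $v_h$ a uniformizer. Then its $\mathcal O_{D_h}^\times$-torsor of isomorphisms with the height $h$ Honda group is connected over $\kappa((s))$.

**Lemma 2.2.** *The ring $(\pi_*E_n/I_j)^{\mathbb G_n}$ is $\mathbb Z_p$ for $j=0$, $\mathbb F_p[v_j]$ for $0<j<n$, and $\mathbb F_p[v_n^{\pm1}]$ for $j=n$.*

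*Proof.* The case $j=n$ follows from the action of $k^\times\rtimes\mathrm{Gal}$.

Let $j=n-1>0$ (compare [Tor03]). By Lemma 2.1, $\mathcal O_D^\times$ acts on $k((u_j))$ through an infinite group. A nonconstant invariant would give an invariant $y$ of positive valuation, and then the group would fix the subfield $k((y))$ of finite index. Hence $k((u_j))^{\mathbb G_n}=\mathbb F_p$. If $f\neq0$ is an invariant of degree $t$ and valuation $s$, then $f^{|v_j|}/v_j^t$ is a nonzero constant. So $t=s|v_j|$ and $f\in\mathbb F_p\cdot v_j^s$.

We now descend on $j$. Put $h=j+1$, with $1<h<n$, and let $P=\pi_*(E_h\otimes E_n)$. This ring is flat over $\pi_*E_h$ and has commuting actions of $\mathbb G_h$ and $\mathbb G_n$. The ring $P_0/I_h$ is a pro-étale $\mathbb G_h$-torsor over $A=(R/I_h)[u_h^{-1}]$.

Let $x\in P_0/I_h$ be $\mathbb G_n$-invariant. The polynomial whose roots are its $\mathbb G_h$-conjugates has coefficients in $A^{\mathbb G_n}$, which is $\mathbb F_p$ by induction. So $x$ is algebraic over $\mathbb F_p$. Apply Gross's theorem to the completion of $R/I_h$ at $I_{h+1}$. It shows that the torsor is geometrically connected over each component of $\mathbb F_{p^h}\otimes A$. Hence $x\in(\mathbb F_{p^h}\otimes k)^{\mathbb G_n}=\mathbb F_{p^h}$.

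Thus $(P/I_h)^{\mathbb G_n}=\pi_*E_h/I_h$. Flatness and the five lemma give
$$\big(P/(I_j,v_j^a)\big)^{\mathbb G_n}=\pi_*E_h/(I_j,v_j^a)\qquad(a\geq1).$$
An invariant $f\in\pi_*E_n/I_j$ is fixed in $P$ by both groups. Passing to the limit over $a$, it determines an element $f'\in(\pi_*E_h/I_j)^{\mathbb G_h}$, and this ring is $\mathbb F_p[v_j]$ by the previous case. The map $\pi_*E_n/(I_j,v_j^a)\to P/(I_j,v_j^a)$ is injective, as one sees by filtering by powers of $v_j$. So $f=f'$.

For $j=0$, the action of the centre confines invariants to degree $0$. They reduce to $\mathbb F_p$ mod $p$, so they form $\mathbb Z_p$. ∎

**Construction 2.3.** Let $E=E_n^{h\mu_{p-1}}$ and $G=\mathbb G_n/\mu_{p-1}$. The $K(n)$-local Amitsur complex of $E$ is $E^\bullet=C(G^\bullet,E)$, with totalization $L_{K(n)}\mathbb S$ [DH04]. Put $e^\bullet=\tau_{\geq0}E^\bullet$.

The object $\mathcal L=\tau_{\geq q}E^\bullet$ of $\mathrm{Perf}(e^\bullet)$ is invertible. The natural map $\tau:\mathcal L\to\mathbf 1$ has cofibre $\pi_0e^\bullet$. Write $\iota^*$ and $\iota_*$ for base change and restriction along $e^\bullet\to\pi_0e^\bullet$.

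The rings $C(G^s,R)$ are flat over $R$, and $R$ is regular. So $\mathrm{Perf}(\pi_0e^\bullet)$ has a bounded $t$-structure, whose heart consists of finitely generated $R$-modules with a continuous semilinear $G$-action. Put $\mathcal O(i)=\pi_{qi}E$, so that $\iota^*\mathcal L=\Sigma^q\mathcal O(1)$. The Postnikov filtration of $\pi_0e^\bullet\otimes_{e^\bullet}\pi_0e^\bullet$ gives a natural cofibre sequence
$$\Sigma^{q+1}X(1)\to\iota^*\iota_*X\to X.\tag{2}$$

Let $\mathcal D_0$ be the thick subcategory generated by the $\mathcal O(i)$, and let $\mathcal D\subset\mathrm{Perf}(e^\bullet)$ be its preimage under $\iota^*$. The simple objects of finite length in the heart are the twists of $\mathcal O/I_n$, so $\mathcal D_0$ contains every object with finite homotopy groups.

Let $\mathcal D^\tau\subset\mathcal D$ be the thick subcategory generated by $\iota_*\mathcal D_0$, and let $\mathcal D[\tau^{-1}]$ be the idempotent completion of $\mathcal D/\mathcal D^\tau$. Finally, put $F=K(\mathcal D,\mathcal D_0)$.

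We use devissage in the following form [BL23]: if $A$ is a coconnective ring and $\pi_0A$ is a finite product of fields, then $K(\pi_0A)\simeq K(A)$.

**Proposition 2.4.** *The category $\mathcal D[\tau^{-1}]$ is a full subcategory of $\mathrm{Perf}(E^\bullet)$ containing $\mathrm{Perf}(L_{K(n)}\mathbb S)$. If $N_i$ is the kernel of $\pi_iF\to K_i(\mathcal D[\tau^{-1}])$, then $N_i/p$ is finite.*

*Proof.* We have $X/\tau=\iota_*\iota^*X$, and $\tau$ acts nilpotently on each object of $\mathcal D^\tau$. So mapping spectra in the quotient are $\mathrm{colim}_w\,\mathrm{map}(X,X'\otimes\mathcal L^{-w})$. This colimit commutes with the totalization, because $E^\bullet/\mathcal L^{-w}$ becomes arbitrarily coconnective. The first claim follows.

Put $\mathcal O_j=\mathcal O/I_j$ and $d_j=|v_j|/q$, with $v_0=p$. There are cofibre sequences
$$\mathcal O_j(-d_j)\xrightarrow{v_j}\mathcal O_j\to\mathcal O_{j+1},\qquad \mathcal O_{n+1}=0.$$
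Filter $\mathcal D_0$ by the thick subcategories generated by the twists of $\mathcal O_j$. The map $v_j$ acts nilpotently on $\mathcal O_{j+1}^\vee\otimes\mathcal O_j$, since this object is bounded and its homotopy is killed by $v_j$. So in the $j$th subquotient, the mapping spectra between twists of $\mathcal O_j$ are obtained by inverting $v_j$.

These mapping spectra are coconnective, and Lemma 2.2 computes their $\pi_0$. By devissage, the subquotient has $K$-theory $\bigoplus_{\mathbb Z}K(\mathbb Q_p)$ for $j=0$ and $\bigoplus_{\mathbb Z/d_j}K(\mathbb F_p)$ for $j>0$. Twisting shifts the summands.

Filter $\mathcal D^\tau$ in the same way, using the objects $\iota_*\mathcal O_j$. By (2), the mapping spectra in its subquotients are again coconnective, with the same $\pi_0$. Devissage therefore shows that $\iota_*:K(\mathcal D_0)\to K(\mathcal D^\tau)$ is an equivalence.

By (2) and additivity, $\iota^*\iota_*=1-t$ on $K(\mathcal D_0)$, where $t$ is the twist by $\mathcal O(1)$. The localization sequence then gives a fibre sequence
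$$F\to K(\mathcal D[\tau^{-1}])\to K(\mathcal D_0)/(1-t).$$
The last term is a finite extension of $K(\mathbb Q_p)$ and shifts of $K(\mathbb F_p)$. These have finite mod $p$ homotopy groups [Wei05], and $N_i$ is a quotient of $\pi_{i+1}$ of the last term. ∎

## 3. Topological cyclic homology

In this section we collect the trace methods that we need. Call a small stable category *weighted* if it has a set of generators whose mapping spectra are connective. Call $\mathcal A$ *resolvable* if there are localization sequences $\mathcal A_s\to\mathcal W_s\to\mathcal A_{s+1}$ for $0\le s<c$, with $\mathcal A_0=\mathcal A$ and with $\mathcal A_c$ and all $\mathcal W_s$ weighted.

The next lemma is a version of the resolution theorem of Levy and Sosnilo [LS25]. We include a proof, which follows their method.

**Lemma 3.1.** *Let $\mathcal G$ be a set of generators of $\mathcal A$. For $Y\in\mathrm{Ind}(\mathcal A)$, write $Y\geq a$ if $\mathrm{map}(X,Y)$ is $a$-connective for all $X\in\mathcal G$. Suppose that for some $c\geq0$:*

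1. *every $X\in\mathcal G$ is $\geq-c$;*
2. *every $Y\geq0$ is a filtered colimit of objects of $\mathcal A$ that are $\geq-c$.*

*Then $\mathcal A$ is resolvable.*

*Proof.* We induct on $c$, the case $c=0$ being clear. Call $Z$ *negative* if $\mathrm{map}(Z,Y)$ is connective whenever $Y\geq0$.

Given $Z$, attach cells to kill all maps $\Sigma^{-j}X\to Z$ with $j\geq1$ and $X\in\mathcal G$, and repeat countably often. This gives a map $Z\to Z^+$ with $Z^+\geq0$. The cofibre is negative, because maps from it to any $Y\ge0$ form the limit of a tower with connective fibres.

Start with $Z_0\in\mathcal G$, and put $Z_{s+1}=Z_s^+/Z_s$. For $s\leq c$, the object $Z_s$ is negative and $\geq s-c$. So $Z_0^+,\dots,Z_{c-1}^+,Z_c$ are both negative and $\geq0$. Let $\mathcal G'$ be the set of all these objects. It generates a weighted thick subcategory $\mathcal W\subset\mathrm{Ind}(\mathcal A)$ containing $\mathcal A$.

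Suppose $W\in\mathcal W$ is $\geq0$, and write $W=\mathrm{colim}\,W_a$ as in (2). For $P\in\mathcal G'$ we have
$$\mathrm{map}_{\mathcal W/\mathcal A}(P,W)=\mathrm{colim}_a\,\mathrm{map}(P,W/W_a),$$
which is $(1-c)$-connective. This gives (1) for $(\mathcal W/\mathcal A,\mathcal G')$ with constant $c-1$.

It also gives (2). Indeed, let $Y\in\mathrm{Ind}(\mathcal W/\mathcal A)\subset\mathrm{Ind}(\mathcal W)$ have connective mapping spectra from $\mathcal G'$. As $\mathcal W$ is weighted, $Y$ is a filtered colimit of finite complexes with cells $\Sigma^jP$ for $j\geq0$. The displayed formula applies to each of these. ∎

Let $M=\Sigma^{2p-3}\mathbb S/p$, and let $\Lambda$ be the free $\mathbb E_1$-ring on $M$. For an autoequivalence $g$ of $\mathcal A$, let $\mathcal A[M;g]$ be the tensor algebra on the bimodule $g\otimes M$. Its mapping spectra are $\bigoplus_{w\ge0}\mathrm{map}(X,g^wX')\otimes M^{\otimes w}$. In particular, $\mathcal A[M;1]$ generates $\mathcal A\otimes\Lambda$.

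The spectrum $\mathrm{THH}(\mathcal A[M;g])$ is a graded cyclotomic spectrum [AMMN22, Appendix A], so Frobenius multiplies the weight by $p$. By the standard formula for tensor algebras (see [LM12]), its part of weight $w\geq1$ is
$$S^1_+\wedge_{C_w}\big(\mathrm{THH}(\mathcal A;g^w)\otimes M^{\otimes w}\big).$$

Suppose the spectra $\mathrm{THH}(\mathcal A;g^w)$ are uniformly bounded below. By the formula for $\mathrm{TC}$ in [NS18], the relative $\mathrm{TC}$ then has a complete filtration with graded pieces
$$\Sigma\big(\mathrm{THH}(\mathcal A;g^w)\otimes M^{\otimes w}\big)_{hC_w}.\tag{3}$$
All positive weights are $p$-power torsion, so only the Frobenius at $p$ matters. Hence the weights $1,p,\dots,p^N$ form a quotient cyclotomic spectrum. We denote its $\mathrm{TC}$ by $\mathrm{TC}_N(\mathcal A;g)$.

**Lemma 3.2.** *Let $\mathcal A$ be resolvable. Then the homotopy groups of $K(\mathcal A\otimes\Lambda,\mathcal A)$ are $p$-power torsion. For $N$ large, they surject onto those of $\mathrm{TC}_N(\mathcal A;1)$ in degrees $\le2p-2$.*

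*Proof.* For a map of connective rings that is an isomorphism on $\pi_0$, relative $K$-theory agrees with relative $\mathrm{TC}$ [DGM13]. A weighted category $\mathcal W$ is a filtered colimit of categories of perfect modules over connective rings. By (3), the relative $\mathrm{TC}$ of $\mathcal W\otimes\Lambda\to\mathcal W$ commutes with this colimit. So the two relative terms agree for $\mathcal W$.

Tensoring with $\Lambda$ preserves localization sequences, so they agree for $\mathcal A$. The resolution also shows that $\mathrm{THH}(\mathcal A)$ is bounded below. The connectivity of (3) thus tends to infinity with $w$, and the weights that are powers of $p$ form a direct summand. Both claims follow. ∎

Finally, let $\mathcal B$ be any category enriched in nonnegatively filtered spectra. The Dennis trace gives a natural *leading term* map
$$K(\mathcal B,\mathrm{gr}^0\mathcal B)\to\mathrm{gr}^1\mathrm{THH}(\mathcal B)=S^1_+\wedge\mathrm{THH}(\mathrm{gr}^0\mathcal B;\mathrm{gr}^1\mathcal B)\to\Sigma\,\mathrm{THH}(\mathrm{gr}^0\mathcal B;\mathrm{gr}^1\mathcal B).\tag{4}$$
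For $\mathcal B=\mathcal A[M;g]$, it is the projection to the piece $w=1$ of (3).

## 4. Conjugacy classes

In this section we construct the category $\mathcal J$ and prove Theorem 4.4, which is the source of our classes.

Let $\mu\subset\mathbb Z_p^\times$ be the torsion subgroup, and put
$$\Gamma=\mathbb G_n/\mu,\qquad\Gamma^0=\mathcal O_D^\times/\mu,\qquad E'=E_n^{h\mu},\qquad B=\tau_{\geq0}E'.$$
We need three properties of $E'$:

- $\pi_0E'\to R$ is surjective with nilpotent kernel;
- each $\pi_tE'$ is finitely generated over the noetherian ring $\pi_0E'$;
- $E'$ has a unit in some degree $r>0$.

For odd $p$ these are clear, since $E'=E$. For $p=2$ they follow from Hahn and Shi's computation of the homotopy fixed point spectral sequence [HS20, Theorem 1.2]. We also write $\mathfrak m$ for the maximal ideal of $\pi_0B$.

For a closed subgroup $H\subset\Gamma$, put $B_H^\bullet=\tau_{\geq0}C(H^\bullet,E')$. Let $\mathcal M_H\subset\mathrm{Mod}(B_H^\bullet)$ consist of the objects whose underlying $B$-module is $\mathfrak m$-power torsion. Put
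$$\mathcal J_H=\mathcal M_H^\omega,\qquad\mathcal J=\mathcal J_\Gamma.$$
On torsion modules, base change to $B_H^s$ forms locally constant functions on $H^s$. So the homotopy groups of an object of $\mathcal M_H$ are discrete $H$-modules.

Fix a uniform open subgroup $U_0\subset\Gamma^0$ that is normal in $\Gamma$. From now on, $U$ ranges over the open subgroups of $U_0$ that are normal in $\Gamma$. They have cohomological dimension $n^2$, so $(-)^{hU}$ preserves colimits on $\mathcal M_U$.

**Lemma 4.1.** *There is an object $V\in\mathrm{Perf}(B_{U_0}^\bullet)$ whose underlying module is a Koszul complex $B/(a_0,\dots,a_{n-1})$, where the $a_j\in\pi_0B$ generate an $\mathfrak m$-primary ideal.*

*Proof.* We use the usual argument for producing self maps [HS98]. For $r\mid b$, let $\mathcal L_b=\Sigma^{-b}\tau_{\geq b}C(U_0^\bullet,E')$. Its underlying module is free of rank one. Let $I'_j\subset\pi_0B$ be the preimage of $I_j$.

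Start with $V_1=\mathbf 1/p$. Suppose that $V_j$ is underlain by a Koszul complex on elements generating an ideal with radical $I_j'$. Then a power of $I_j'$ kills $\pi_*\mathrm{End}_B(V_j)$.

Lift a power of $v_j$ to some $\pi_bE'$ with $r\mid b$. The lift is invariant modulo $I_j'$, so its high $p$-power powers are invariant modulo any given power of $I'_j$. Such a power defines a central element of $H^0$ in the multiplicative spectral sequence
$$\bigoplus_b H^s\big(U_0;\pi_t(\mathrm{End}_B(V_j)\otimes\mathcal L_b)\big)\Rightarrow\bigoplus_b\pi_{t-s}\,\mathrm{map}(V_j,V_j\otimes\mathcal L_b).$$
This spectral sequence vanishes for $s>n^2$ and is killed by a power of $p$. By the Leibniz rule, a further $p$-power power survives. Let $V_{j+1}$ be the cofibre of the resulting map, and put $V=V_n$. ∎

**Lemma 4.2.** *The objects $\mathrm{Ind}_U^\Gamma V$ are compact generators of $\mathcal M_\Gamma$, and $\mathcal J$ is resolvable.*

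*Proof.* We have $\mathrm{map}(\mathrm{Ind}_U^\Gamma V,Y)=(V^\vee\otimes Y)^{hU}$, so these objects are compact. The colimit of these spectra over $U$ is $V^\vee\otimes Y$. A torsion module $Y$ is built from $V^\vee\otimes Y$ by extensions and filtered colimits. Consequently, if all the spectra $\mathrm{map}(\mathrm{Ind}_U^\Gamma V,Y)$ have homotopy in a given interval of degrees, then so does $Y$. In particular, the objects generate.

Condition (1) of Lemma 3.1 holds with $c=n^2+n$. For condition (2), let $Y\geq0$, so that $Y$ is connective. Let $Y'\to Y\to Y''$ be its truncation sequence for the $t$-structure generated by the $\mathrm{Ind}_U^\Gamma V$. Then $Y'$ is connective, and hence so is $Y''$. But $Y''$ lies in negative degrees by the first paragraph.

So $Y=Y'$. It is therefore a filtered colimit of finite complexes whose cells are nonnegative suspensions of generators. These complexes are $\geq-c$. ∎

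The same argument applies to $\mathcal M_U$. Thus, for any fixed $U$, the category $\mathcal J$ is generated by the objects $\mathrm{Ind}\,X$ with $X\in\mathcal J_U$. Their mapping spectra are graded by $\Gamma/U$:
$$\mathrm{map}(\mathrm{Ind}\,X,\mathrm{Ind}\,X')=\bigoplus_{\gamma\in\Gamma/U}\mathrm{map}(X,\gamma^*X').$$

The cyclic bar construction of a group-graded category splits according to the conjugacy class of the product of the degrees (compare [Ver10]). Frobenius is induced by the Tate diagonal, so it carries the summand of $\gamma$ to that of $\gamma^p$. Shrinking $U$ refines the splitting. We therefore obtain a summand $\mathrm{THH}(\mathcal J)[Z]$ for each clopen, conjugation invariant subset $Z\subset\Gamma$.

We next choose a torus. Let $L=\mathbb Q_p(\Pi)$. Its group of roots of unity is $\mu$, for the following reasons:

- If $p$ is odd and $\zeta_p\in L$, then $L$ contains $(p-1)$st roots of both $p$ and $-p$, hence of $-1$. This is impossible, as the residue field is $\mathbb F_p$.
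- If $p=2$, then $X^n-2$ stays irreducible over $\mathbb Q_2(\sqrt{-1})$ by Capelli's criterion, so $\sqrt{-1}\notin L$.

The image of $L^\times$ in $\Gamma$ is therefore
$$T=T^0\times\langle\Pi\rangle,\qquad T^0=\mathcal O_L^\times/\mu\cong\mathbb Z_p^n,\qquad\langle\Pi\rangle\cong\mathrm{Gal}(k/\mathbb F_p).$$
Choose $c_1=1+\Pi$ and $c_2,\dots,c_n\in1+\Pi\mathcal O_L$ so that they map to a basis of $T^0$. Let $\Delta=\mathbb Z^n\times\langle\Pi\rangle\subset T$ be the discrete group generated by these elements and $\Pi$.

Call $g\in1+\Pi\mathcal O_L$ *$N$-regular* if $g^{p^N}$ generates $L$ and has nonzero trace. For $j\leq N$, the element $g^{p^j}$ then generates $L$, and its centralizer in $\Gamma$ is $T$. The trace condition ensures that $g^{p^N}$ is not conjugate to a nontrivial $\mu$-multiple of itself. The $N$-regular elements are dense, and each conjugacy class meets $T^0$ in a finite set.

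For $x\in T^0$, the forgetful functor $f^*:\mathcal J\to\mathcal J_1$ and the equivalences $f^*X\simeq x^*f^*X$ induce a map
$$\rho_x:\mathrm{THH}(\mathcal J)\to\mathrm{THH}(\mathcal J_1;x)^{h\Delta}.$$

**Lemma 4.3.** *If $x\in T^0$ has centralizer $T$, then $\rho_x$ induces an equivalence*
$$\mathrm{colim}_{Z\ni x}\,\mathrm{THH}(\mathcal J)[Z]\simeq\mathrm{THH}(\mathcal J_1;x)^{h\Delta}.$$

*Proof.* For a closed subset $S\subset\Gamma$, let $\mathcal H(S)$ be the trace of the endofunctor of $\mathcal M_1$ that takes $Y$ to the locally constant sections of $s\mapsto s^*Y$ over $S$. This is a conjugation equivariant sheaf on $\Gamma$, with stalks $\mathrm{THH}(\mathcal J_1;s)$. It takes decreasing intersections to colimits.

Let $A=\mathrm{colim}_{U'}\,C(U/U',\mathbf 1)$ in $\mathrm{Mod}(B_U^\bullet)$, and let $\bar A$ be the cofibre of its unit. On $\mathcal M_U$, tensoring with $A$ is the composite $f_*f^*$ of the forgetful functor and its right adjoint.

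Each $\bar A^{\otimes m}$ is a sequential colimit of objects underlain by finite free modules. So $\mathrm{map}(\bar A^{\otimes m},\mathbf 1)$ is $(-n^2-1)$-connective, and $\Sigma^{-m}\bar A^{\otimes m}\to\mathbf 1$ is null for large $m$. Hence the Amitsur resolution of the identity by the functors $(f_*f^*)^{\bullet+1}$ stays convergent after applying any exact functor. Taking traces and using their cyclic invariance gives
$$\mathrm{THH}(\mathcal J_U;\gamma)\simeq\mathrm{Tot}\,C(U^\bullet,\mathcal H(\gamma U))=\mathcal H(\gamma U)^{hU}.$$

On $\mathcal M_\Gamma$, the identity is both the homotopy orbits and the homotopy fixed points of $\Gamma/U$ acting on $\mathrm{Ind}\circ\mathrm{Res}$, and the norm identifies the two. Taking traces again gives, for $U$ small,
$$\mathrm{THH}(\mathcal J)[Z]\simeq\big(\mathcal H(Z)^{hU}\big)_{h\Gamma/U}.$$
It also identifies $\rho_x$ with the norm map to $\mathcal H(Z)^{h\Gamma}$, followed by evaluation at $x$. The displayed formula is unchanged when $U$ shrinks, so we may hold $U$ fixed as $Z$ varies.

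As $Z$ shrinks to the conjugacy class $\Gamma/T$ of $x$, the colimit of $\mathcal H(Z)$ is coinduced from $Y=\mathrm{THH}(\mathcal J_1;x)$. The map in the statement therefore becomes
$$\big(Y^{h(T\cap U)}\big)_{hT/(T\cap U)}\xrightarrow{\ \mathrm{Nm}\ }Y^{hT}\to Y^{h\Delta}.$$

The homotopy groups of $Y$ are discrete and $p$-power torsion. So fixed points for $T^0$ and its open subgroups can be computed using the corresponding lattices in $\mathbb Z^n$. This shows that the second map is an equivalence.

It also shows that the norm for $T^0/(T\cap U)$ is an equivalence, since this group acts freely on the finite complex $B(\mathbb Z^n\cap U)$. Finally, $\langle\Pi\rangle$ acts semilinearly over the Galois extension $\mathbb S_p\to\mathbb S_{W(k)}$, so its norm is an equivalence too. ∎

For $g\in T^0$, the same equivalences $f^*X\simeq g^*f^*X$ give a $\Delta$-equivariant graded functor $\mathcal J[M;1]\to\mathcal J_1[M;g]$, where $\Delta$ acts trivially on the source.

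**Theorem 4.4.** *Let $g_1,\dots,g_m$ be $N$-regular, and suppose that the $g_l^{p^N}$ are pairwise nonconjugate in $\Gamma$. Then*
$$\mathrm{TC}_N(\mathcal J;1)\to\prod_{l=1}^m\mathrm{TC}_N(B;g_l)^{h\Delta}$$
*is surjective on homotopy groups.*

*Proof.* Let $g$ be one of the $g_l$, and let $x=g^{p^j}$ with $j\le N$. The spectrum $\mathrm{THH}(B;x)$ is a connective commutative ring with $\pi_0=\pi_0B/(xa-a)$. By Lemma 2.1, its mod $p$ homotopy is $\mathfrak m$-power torsion. So the map from its torsion part $\mathrm{THH}(\mathcal J_1;x)$ is an equivalence mod $p$. By (3), we may replace $B$ by $\mathcal J_1$ in the statement.

Let $X$ and $X_g$ be the cyclotomic spectra that define $\mathrm{TC}_N(\mathcal J;1)$ and $\mathrm{TC}_N(\mathcal J_1;g)$. For a clopen invariant subset $Z\subset\Gamma^0$, put
$$Z_j=\{y\in\Gamma^0:y^{p^{N-j}}\in Z\}.$$
Let $X^Z\subset X$ be the sum, over $j\le N$, of the part of weight $p^j$ supported on $Z_j$. Since $Z_j^p\subset Z_{j+1}$, this is a cyclotomic subobject. Moreover, $X^{Z\sqcup Z'}=X^Z\oplus X^{Z'}$ as cyclotomic spectra.

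We check that $X\to X_g$ respects these decompositions. The image of $\mathrm{Ind}\,P$ in $\mathcal J_1$ is $\bigoplus_{h\in\Gamma/U}h^*P$. Index the summands so that a map of degree $\gamma$ carries summand $h$ to summand $h\gamma$, and the generator $M$ carries summand $h$ to summand $g^{-1}h$.

Now give the weight $w$ maps from summand $h$ to summand $h'$ the degree $h^{-1}g^wh'$. This defines a $\Gamma/U$-grading on the target. The functor preserves it, and so does $\Delta$, which commutes with $g$. Every closed loop of weight $w$ has degree conjugate to $g^w$. Hence $X^Z\to X_g$ is canonically and $\Delta$-equivariantly null if $g^{p^N}\notin Z$.

Let $Z$ run through a decreasing neighbourhood basis of the conjugacy class of $g^{p^N}$. The projections between the $X^Z$ then give a map
$$\mathrm{colim}_Z\,\mathrm{TC}(X^Z)\to\mathrm{TC}(X_g)^{h\Delta}.\tag{5}$$
The sets $Z_j$ shrink to the class of $g^{p^j}$. Indeed, a root of $g^{p^N}$ in $\Gamma^0$ lies in $T\cap\Gamma^0=T^0$, which is torsion free.

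Both sides of (5) have finite filtrations by weight, with graded pieces as in (3). The functor $(-)^{h\Delta}$ commutes with the homotopy orbits in (3), because $B\mathbb Z^n$ is finite and $\langle\Pi\rangle$ acts semilinearly over $\mathbb S_{W(k)}$. By Lemma 4.3, the map (5) is an equivalence on each graded piece, so it is an equivalence.

Thus any class in the $l$th factor lifts to $\mathrm{TC}(X^Z)$ for all small enough $Z$ around $g_l^{p^N}$. Once $Z$ avoids the other $g_{l'}^{p^N}$, this lift maps to zero in the other factors. ∎

## 5. The main theorem

We now feed the classes of Theorem 4.4 into Proposition 2.4.

**Theorem A.** *For $2p-1-n\le i\le2p-2$, the $p$-power torsion of $K_i(\mathrm{Sp}_{K(n)}^\omega)$ has image of infinite $p$-rank in $K_i(L_{K(n)}\mathbb S)$. Hence $K_i$ of each category in (1) contains $\bigoplus_0^\infty\mathbb Z/p$.*

*Proof.* Write $i=2p-2-j$, where $0\leq j\leq n-1$.

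*The source.* Base change along $B_\Gamma^\bullet\to e^\bullet$ takes $\mathcal J$ to perfect objects whose reductions mod $\tau$ have finite homotopy groups. So it defines a functor $\mathcal J\to\mathcal D$.

Filter the mapping spectra of $\mathcal D$ by $\mathrm{map}(X,X'\otimes\mathcal L^w)$. They are then modules over the filtered commutative ring $\mathrm{Tot}\,\tau_{\geq qw}E^\bullet$. The element $\alpha_1$, which is $\eta$ when $p=2$, extends to a map $M\to\mathbb S$. This map lifts to filtration $1$ in that ring, because its $\mathrm{gr}^0$ is coconnective. We obtain a filtered functor $\mathcal J[M;1]\to\mathcal D$, and hence a map
$$K(\mathcal J\otimes\Lambda,\mathcal J)\to F.$$

After inverting $\tau$, the objects of $\mathcal J$ become descent data for $E$ with degreewise finite homotopy groups. By $K(n)$-local descent [Mat16, §10] and the characterization of small objects in [HS99, Theorem 8.5], these come from $\mathrm{Sp}_{K(n)}^\omega$. So the composite to $K(\mathcal D[\tau^{-1}])$ factors through the $K$-theory of each category in (1), in order.

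*The detecting maps.* Regard $\mathbb Z^n=\langle c_1,\dots,c_n\rangle$ as a subgroup of $G$. For $g\in1+\Pi\mathcal O_L$, compose the leading term (4) with the forgetful functor twisted by $g$, and then with reduction mod $\mathfrak m$:
$$F\to\Sigma^{q+1}\mathrm{THH}(\mathcal D_0;\mathcal O(1))\to\Sigma^{q+1}\mathrm{THH}(R;g^*\pi_qE)^{h\mathbb Z^n}\to\Sigma^{q+1}k^{h\mathbb Z^n}.$$
Here $\mathbb Z^n$ and $g$ act trivially on $\pi_qE/\mathfrak m\cong k$. On $\pi_i$ we obtain a homomorphism
$$\delta_g:\pi_iF\to H^{j+1}(\mathbb Z^n;k).$$

The element $\alpha_1$ is detected by the cobar class $[t_1]$. Up to a unit, its image in $H^1(\mathbb Z^n;k)$ is the homomorphism $t_1$ that sends $1+a\Pi+\cdots$ to $a$ [Rav86, Chapter 6].

Let $z\in\pi_iK(\mathcal J\otimes\Lambda,\mathcal J)$. By naturality of (4), $\delta_g(z)$ is computed from the image of $z$ in $\mathrm{TC}_N(B;g)^{h\Delta}$. One takes its leading term in $(\mathrm{THH}(B;g)\otimes M)^{h\mathbb Z^n}$, reduces $\mathrm{THH}(B;g)$ to $k$, and multiplies by $\alpha_1$.

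*The classes.* Choose $N$ as in Lemma 3.2, which applies to $\mathcal J$ by Lemma 4.2. By (3), there is a class $a\in\pi_{2p-2}\mathrm{TC}_N(\mathbb S;1)$ whose leading term is the bottom cell of $M$.

Let $\zeta_1,\dots,\zeta_n\in\pi_{-1}\mathbb S^{B\Delta}$ be dual to $c_1,\dots,c_n$, and put $y=\zeta_2\cdots\zeta_{j+1}$. The unit $\mathbb S\to B$ is equivariant, so $ay$ defines a class in $\pi_i\mathrm{TC}_N(B;g)^{h\Delta}$ for every $g$.

Given $m$, choose $g_1,\dots,g_m$ as in Theorem 4.4. That theorem and Lemma 3.2 give classes
$$z_1,\dots,z_m\in\pi_iK(\mathcal J\otimes\Lambda,\mathcal J)$$
such that $z_l$ maps to $ay$ at $g_l$ and to zero at the other $g_{l'}$. Thus $\delta_{g_{l'}}(z_l)=0$ for $l'\neq l$, while $\delta_{g_l}(z_l)$ is a unit multiple of
$$t_1\zeta_2\cdots\zeta_{j+1}.$$
This product is nonzero because $t_1(c_1)=1$.

*Conclusion.* Let $S$ be the image of $\pi_iK(\mathcal J\otimes\Lambda,\mathcal J)$ in $K_i(\mathcal D[\tau^{-1}])$. The map $(\delta_{g_l})_l$ takes values in an $\mathbb F_p$-vector space, and the $z_l$ have independent images. Hence
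$$\dim S/p\ \geq\ m-\dim N_i/p.$$
By Proposition 2.4, the last dimension is finite, and it does not depend on $m$. So $S/p$ is infinite.

The image of $\pi_iK(\mathcal J\otimes\Lambda,\mathcal J)$ in $K_i$ of each category in (1) is $p$-power torsion by Lemma 3.2, and it surjects onto $S$. A $p$-power torsion abelian group with infinite reduction mod $p$ contains $\bigoplus_0^\infty\mathbb Z/p$. ∎

## 6. Euler characteristics

We finish with the consequences in degrees $\leq0$.

*Proof of Corollary B.* When $n\geq2p-1$, Theorem A applies with $i=0$. Any homomorphism $K_0(\mathrm{Sp}_{K(n)}^\omega)\to\mathbb Z$ kills the torsion. Dense stable subcategories correspond to subgroups of $K_0$ [Tho97], and $\bigoplus_0^\infty\mathbb Z/p$ has uncountably many subgroups. This proves (1).

For (2), choose a compact $K(n)$-local spectrum whose class in $K_0(L_{K(n)}\mathbb S)$ is a nonzero torsion element. The class of a finite cell module is an integer multiple of the class of the unit. The unit has infinite order, as one sees by base change to $E_n$ and taking ranks. So the chosen spectrum is not a finite cell module.

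Statement (3) is Theorem A for negative $i$. ∎
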